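\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rems}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Krel}{\mathbf{K}^{\mathrm{rel}}}
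\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cs}{cs}

\begin{document}
\title{Chern--Simons invariants and the algebraic $K$-theory of $\II_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute all higher algebraic $K$-groups of the ultrapower $R^\omega$ of the hyperfinite $\II_1$ factor, and of a family of factors into which every separable tracial von Neumann algebra embeds. They vanish in positive even degrees, and the imaginary parts of the Chern--Simons classes identify them with $\R$ in odd degrees. Consequently the $\alpha$-invariant of a flat bundle, unitary or not, is the $K$-theory class of its extension of scalars to such a factor.
\end{abstract}

\section*{Introduction}
The classes of Chern and Simons \cite{CS} are odd cohomology classes attached to a flat vector bundle. By inverting the Chern character, Atiyah, Patodi and Singer \cite{APS} turned them into an element of $K$-theory, the $\alpha$-invariant. Its coefficients are $\C/\Z$, or $\C$ when the bundle comes with a trivialisation. They also proposed that von Neumann algebras should give a definition of this element in which no differential form appears.

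For unitary holonomy such a definition was found by Antonini, Azzali and Skandalis \cite{AAS1}. They went on to define $KK$-theory with real coefficients as a limit over all $\II_1$ factors, or equivalently over all tracial $C^*$-algebras \cite{AAS2}. Mohsen \cite{Mo} constructed a universal element in this theory, and extended the construction to unitary flat bundles over tracial $C^*$-algebras. As he points out, the method cannot cover general holonomy, because the classes it produces are real.

Two questions remain. Do $\II_1$ factors define the $\alpha$-invariant of every flat bundle? And does a flat bundle keep any other invariant once its scalars are extended to a large $\II_1$ factor? Both are questions about algebraic $K$-theory, whose cycles are flat bundles.

For a $\II_1$ factor, $K_0$ is $\R$ by the dimension function, and $K_1$ is $\R$ by the Fuglede--Kadison determinant \cite{FH,LR}. The determinant has higher analogues, built from the relative Chern character of Karoubi \cite{Ka,CK}; see also \cite{HKS,DT}. As far as we know, the higher $K$-groups have not been computed for any $\II_1$ factor. The theorems of Suslin and Wodzicki \cite{SW} and of Corti\~nas and Thom \cite{CT} concern algebras stabilised by an operator ideal, and do not apply to a finite algebra.

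Let $P$ be a separable tracial von Neumann algebra and put
\[N=(P^{\bar\otimes\N}\rtimes S_\infty)^\omega .\]
This is a $\II_1$ factor containing $P$. For $P=\C$ it is $R^\omega$. Our main result, Theorem \ref{main}, is that for all $j\geq1$
\[K_{2j-1}(N)\cong\R,\qquad K_{2j}(N)=0,\qquad K^\rel_{2j-1}(N)\cong\C,\qquad K^\rel_{2j}(N)=0 .\]
Here $K^\rel$ is the $K$-theory of trivialised flat bundles. The isomorphism with $\C$ is given by the Chern--Simons class, and the one with $\R$ by its imaginary part.

This answers both questions. The relative $K$-theory of $N$ is a model for $K$-theory with complex coefficients, in which the $\alpha$-invariant of any trivialised flat bundle $V$ is simply the class of $V\otimes N$. Over tracial $C^*$-algebras, the Chern--Simons classes are complete $K$-theoretic invariants of flat bundles, up to enlarging the algebra. Moreover the Borel regulator is the map induced by the unit $\C\to R^\omega$. Our proof does not apply to the factor $R$ itself.

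The article is divided as follows.
\smallskip

Section \ref{s1} recalls the Chern--Simons classes and relative $K$-theory.
\smallskip

Section \ref{s2} introduces the factors $N$ and the use we make of tensor powers.
\smallskip

Section \ref{s3} shows that the algebraic Hochschild homology of $N$ over $\Q$ vanishes in positive degrees.
\smallskip

Section \ref{s4} deduces the $K$-theory of the small Schatten ideals of the $\II_\infty$ factor associated with $N$.
\smallskip

Section \ref{s5} proves, by means of infinite tensor products, that the $K$-theory of $N$ injects into that of these ideals.
\smallskip

Section \ref{s6} contains the main theorem and its consequences for $\alpha$-invariants.

\section{Chern--Weil theory and relative $K$-theory}\label{s1}
This section fixes notation and recalls facts from \cite{Ka,CK}.

We write $K_n$ for algebraic $K$-theory. The groups $GL(A)$ and $U(A)$ are discrete, and a superscript ``top'' indicates the norm topology. Homology of groups and spaces has rational coefficients unless others are shown. Hochschild and cyclic homology are algebraic and taken over $\Q$. The relative groups of an ideal $I\subset A$ are denoted by $K_*(A:I)$ and $HC_*(A:I)$.

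\begin{dfn}
For a unital $C^*$-algebra $A$, let $\Krel(A)$ be the homotopy fibre of $BGL(A)^+\to BGL^\tp(A)$, and put $K_n^\rel(A)=\pi_n\Krel(A)$.
\end{dfn}
There is an exact sequence
\begin{equation}\label{les}
K_{n+1}(A)\to K^\tp_{n+1}(A)\to K_n^\rel(A)\to K_n(A)\to K_n^\tp(A).
\end{equation}

A trivialised flat $A$-bundle over a manifold $X$ is a flat connection $\nabla=d+\eta$ on $X\times A^m$. It is classified by a map to the homotopy fibre of $BGL(A)\to BGL^\tp(A)$, and this fibre has an acyclic map to $\Krel(A)$. So the bundle has a class in $[X,\Krel(A)]$. If $\tau$ is a tracial state on $A$, the closed forms
\[\frac{(-1)^{j-1}(j-1)!}{(2\pi i)^j(2j-1)!}\,\tau(\eta^{2j-1})\]
define universal classes $\cs_j\in H^{2j-1}(\Krel(A);\C)$. For compact $X$, the \emph{$\alpha$-invariant} of the bundle is the element of $K^1(X;\C)$ whose Chern character is $\sum_j\cs_j$.

\begin{prop}[\cite{Ka,CK}]\label{CW}\
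\begin{enumerate}
\item Let $A$ be a Banach algebra, possibly without unit, with a continuous trace $\tau$. The Chern character $\ch_j\in H^{2j}(BGL^\tp(A);\C)$ vanishes on $BGL(A)$. It induces $\tau_*$ on $K_{2j}^\tp(A)=K_0(A)$.
\item For a tracial $C^*$-algebra $A$, the composition of $K^\tp_{2j}(A)\to K^\rel_{2j-1}(A)$ with $\cs_j$ is $\pm\tau_*$.
\item The imaginary part of $\cs_j$ comes from a class $b_j\in H^{2j-1}(BGL(A)^+;\R)$. It is represented by $\frac1{2i}$ times the Chern--Simons form of the pair $(\nabla,\nabla^*)$, for any metric.
\item A possibly non-unital $*$-morphism which multiplies the trace by $t$ multiplies $b_j$ by $t$.
\end{enumerate}
\end{prop}
For $A=\C$ the class $b_j$ is a nonzero multiple of the Borel class. By Borel's theorem \cite{Bo}, the map $b_j:K_{2j-1}(\C)\to\R$ is not zero.

\section{Ultrapowers and tensor powers}\label{s2}
In this section we introduce the factors and the rules for computing with commuting copies of their subalgebras.

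A tracial algebra is a von Neumann algebra with a faithful normal tracial state $\tau$. It is called separable if its predual is. Embeddings are unital and preserve the trace. We fix a free ultrafilter $\omega$ on $\N$.

\begin{dfn}
For a separable tracial algebra $P$, put $W(P)=P^{\bar\otimes\N}\rtimes S_\infty$. Here the group $S_\infty$ of finitary permutations permutes the tensor factors.
\end{dfn}
The action is ergodic and the nontrivial conjugacy classes of $S_\infty$ are infinite, so $W(P)$ is a $\II_1$ factor. One has $W(\C)\cong R$. The transpositions $(k,k+1)$ and $(k+1,k+2)$ give two central sequences which do not commute, so $W(P)\cong W(P)\vt R$ by \cite{McD}.

From now on $N=W(P)^\omega$. By the above, $M_d(N)\cong N$ for all $d$.

\begin{lem}\label{std}
Let $Q\subset N$ be a separable von Neumann subalgebra. There is an embedding $Q^{\bar\otimes\N}\vt R\to N$ which is the inclusion on the first factor and has the following property.

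Let $\Sigma$ be a countable set and $D$ a separable hyperfinite tracial algebra. Call an embedding $Q^{\bar\otimes\Sigma}\vt D\to N$ \emph{standard} if it is induced by an injection $\Sigma\to\N$ and an embedding $D\to R$. Then any two standard embeddings are conjugate by a unitary of $N$.
\end{lem}
\begin{proof}
The algebras $W_m=P^{\bar\otimes m}\rtimes S_m$ increase and generate $W(P)$. Grouping the tensor factors in blocks of length $m$ extends the inclusion of $W_m$ to an embedding $W(W_m)\to W(P)$. Since $Q$ is separable, it lies in $\prod_\omega W_{m_k}$ for suitable integers $m_k$. So its inclusion extends to an embedding
\[W(Q)\to\textstyle\prod_\omega W(W_{m_k})\subset N .\]
Applying this to $W(Q)$, we embed $W(W(Q))$ in $N$. This algebra contains $W(Q)\vt R$, where $R$ is generated by the permutations fixing the first index. The required embedding is the restriction to $Q^{\bar\otimes\N}\vt R$.

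On any finite subset of $\Sigma$, two injections into $\N$ differ by an element of $S_\infty$. Two embeddings of $D$ in $R$ are approximately unitarily equivalent for $\|\cdot\|_2$. Hence two standard embeddings are approximately unitarily equivalent. In an ultrapower, a diagonal argument makes them unitarily equivalent.
\end{proof}

Let $0<t\leq1$, and let $f$ be a projection of trace $t$ in a $\II_1$ subfactor of $Q'\cap N$. Its centre-valued trace in $Q'\cap N$ is $t$. So the morphism $Q\to N$, $x\mapsto xf$, does not depend on $f$ up to unitary conjugation. It multiplies the trace by $t$. Since $N$ is the directed union of the algebras $Q$, we obtain endomorphisms
\[\theta_t:K_n(N)\to K_n(N),\qquad b_j\circ\theta_t=t\,b_j .\]
By additivity, $m\,\theta_{1/m}$ is the identity. In particular $K_n(N)$ is torsion free.

Now let $\Gamma$ be a group and let $z\in H_n(\Gamma)$, $n\geq1$, be \emph{primitive}: the diagonal sends $z$ to $z\otimes1+1\otimes z$. Let $\pi$ be a morphism from $\Gamma$ to the invertible group of some $Q^{\bar\otimes\Sigma}\vt D$. We denote by $[\pi]\in H_n(GL(N))$ the image of $z$ under $\pi$ followed by a standard embedding. For unitary $\pi$ we can also take $[\pi]\in H_n(U(N))$. By Lemma \ref{std} the choice of embedding does not matter. Since $z$ is primitive,
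\begin{equation}\label{add}
[\pi\pi']=[\pi]+[\pi']\quad\text{if the images of $\pi$ and $\pi'$ commute.}
\end{equation}
Put $\pi_{1/m}=\pi\otimes e_{11}+1\otimes(1-e_{11})$, where $e_{11}\in M_m(\C)$ is a matrix unit. Then \eqref{add} gives
\begin{equation}\label{mult}
[\pi^{\otimes m}]=m[\pi],\qquad [\pi]=m[\pi_{1/m}].
\end{equation}

The following auxiliary lemma is an infinite repetition argument in the manner of \cite{HM}, with tensor powers in place of direct sums.

\begin{lem}\label{acyc}
$H_n(U(N))=0$ for $n\geq1$.
\end{lem}
\begin{proof}
We use induction on $n$. A class in degree $n$ comes from some $z\in H_n(\Gamma)$ with $\Gamma\subset U(N)$ countable. By the induction hypothesis we can enlarge $\Gamma$, keeping it countable, so that $H_i(\Gamma)=0$ for $0<i<n$. Then $z$ is primitive. Let $Q$ be generated by $\Gamma$, and let $\pi$ be the inclusion.

Let $\Sigma=\coprod_{k\geq0}\Sigma_k$ with $|\Sigma_k|=2^k$. Let $D$ be the commutative algebra with minimal projections $f_k$ of trace $2^{-k-1}$, $k\geq0$. Put
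\begin{equation}\label{Phi}
\Phi(g)=\sum_kg^{\otimes\Sigma_k}f_k,\qquad \Phi'(g)=\sum_kg^{\otimes(\Sigma_k\sqcup\Sigma_k)}f_k .
\end{equation}
The morphism $\Phi'$ is a product of two commuting copies of $\Phi$, so $[\Phi']=2[\Phi]$. Cutting $\Phi$ by $f_0$ and $1-f_0$ writes it as a product of commuting copies of $\pi_{1/2}$ and $\Phi'_{1/2}$. Hence
\[[\Phi]=\tfrac12[\pi]+\tfrac12[\Phi']=\tfrac12[\pi]+[\Phi],\]
and $[\pi]=0$.
\end{proof}

\section{Hochschild homology}\label{s3}
In this section we compute $HH_*(N)$. We first express it through the unitary group $U_\infty=\bigcup_dU(M_d(N))$, so that tensor powers can be used. The next proposition is in the spirit of Djament and Vespa \cite{DV}. The use of Gram matrices and of weights comes from the theory of Euclidean scissors congruences \cite{Du}.

\begin{prop}\label{stable}
For every $N$-bimodule $E$ there is a natural isomorphism
\[HH_q(N,E)\cong H_q(U_\infty;M_\infty(E)),\]
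where $U_\infty$ acts by conjugation on the finite matrices $M_\infty(E)$.
\end{prop}
\begin{proof}
Both sides are homological $\delta$-functors of $E$ which commute with direct sums. Unitaries span $M_d(N)$ over $\Q$, so both equal $E/[N,E]$ for $q=0$. It remains to show that the right side vanishes for $q>0$ and $E=N\otimes_\Q N$. Let $V$ be the space of finitely supported columns over $N$. Taking adjoints of rows identifies $M_\infty(E)$ with $V\otimes_\Q V$.

Let $L_\bullet$ be the nerve of the group $\Q^2$, a simplicial vector space with $L_k=\Q^{2k}$. Then $V\otimes L_\bullet$ is the nerve of $V\oplus V$. A $k$-simplex is a matrix $x$ over $N$ with $2k$ columns.

By polar decomposition and finiteness of $N$, the $U_\infty$-orbit of $x$ is determined by $x^*x$. So the orbits in degree $k$ form the positive cone $C_k$ of the space $S_k$ of self-adjoint elements of $N\otimes L_k\otimes L_k=M_{2k}(N)$. The stabiliser of $x$ consists of the unitaries fixing its range projection. It is a directed union of groups isomorphic to some $U(M_d(N))$, hence is acyclic by Lemma \ref{acyc}. Therefore
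\[H_*((V\oplus V)\rtimes U_\infty)=H_*(C_\bullet).\]

The commutative monoid $C_k$ is cancellative with group completion $S_k$, so $BC_k\to BS_k$ is an equivalence. The simplicial monoids $C_\bullet$ and $S_\bullet$ are connected, so $C_\bullet\simeq\Omega BC_\bullet\simeq\Omega BS_\bullet\simeq S_\bullet$. Now $S_\bullet$ is the fixed part of an involution of $N\otimes L_\bullet\otimes L_\bullet$. Its only nonzero homotopy group is thus $\pi_2\subset N\otimes\Q^2\otimes\Q^2$. Its homology is the symmetric algebra on $\pi_2$, placed in degree $2$.

Let $(s,t)\in(\Q^\times)^2$ act diagonally on $\Q^2$, and so on everything above. The character $st$ occurs in this symmetric algebra only in degree $2$. In the spectral sequence
\[E^2_{q,i}=H_q\big(U_\infty;\textstyle\bigwedge^i(V\oplus V)\big)\Rightarrow H_{q+i}((V\oplus V)\rtimes U_\infty)\]
it occurs only for $i=2$, with eigenspace $H_q(U_\infty;V\otimes V)$. So this group vanishes for $q>0$.
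\end{proof}

Let $\B$ be the algebra of bounded operators on $\ell^2$, and let $M=N\vt\B$ with its trace $\Tr$. Let $e_k\in1\otimes\B$ be the standard projection of trace $k$. We put $e=e_1$ and identify $N$ with $eMe$. For $0<p<\infty$ we consider the following $M$-bimodules (see \cite{FK}):
\begin{itemize}
\item the space $L^p=L^p(M,\Tr)$, and the ideal $\cL^p=L^p\cap M$;
\item the space $L^p_0$ of elements of $L^p$ whose support has finite trace;
\item the ideal $\cF=L^p_0\cap M$, which does not depend on $p$.
\end{itemize}
Cutting $x\in L^p$ by the spectral projection $1_{(1,\infty)}(|x|)$ gives an exact sequence
\begin{equation}\label{MV}
0\to\cF\to\cL^p\oplus L^p_0\to L^p\to0 .
\end{equation}
The ring $\cF$ is the directed union of the corners $qMq$, for finite projections $q\geq e$. These are Morita equivalent to $N$. As $\cF$ has local units, Wodzicki's theorem \cite{Wo} gives
\begin{equation}\label{Morita}
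HH_*(N)=HH_*(\cF)=HH_*(M,\cF).
\end{equation}

In degree $0$ the next lemma is the familiar way of writing projections as sums of commutators; compare \cite{DK}.

\begin{lem}\label{swindle}
The groups $HH_*(M,E)$ vanish in the following cases:
\begin{enumerate}
\item $E=M$, or $E=L^p$ or $\cL^p$ with $p>1$;
\item $E=L^p$ or $L^p_0$ with $p<1$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Let $E'$ be the corresponding bimodule over $M\vt\B$. Let $h\in\B$ belong to all Schatten classes of exponent greater than $1$. The maps $a\mapsto a\otimes1$ on $M$ and $x\mapsto x\otimes h$ on $E$ induce a map
\[\langle h\rangle:HH_*(M,E)\to HH_*(M\vt\B,E').\]
It is linear in $h$. It is unchanged when $h$ is conjugated by a unitary, since inner automorphisms act trivially. If $h$ is a rank one projection, it is an isomorphism by Morita invariance.

Choose orthogonal projections $g_k$ of rank $2^k$, $k\geq0$, whose sum has infinite corank. Take $h=\sum_k2^{-k}g_k$. Halving each $g_k$ with $k\geq1$ writes $2(h-g_0)$ as a sum of two conjugates of $h$. So $\langle g_0\rangle=0$, and $HH_*(M,E)=0$.

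2. A class comes from $Q\vt\B$ and its corresponding bimodule, for some separable $Q\subset N$. By Lemma \ref{std} we have $Q\vt R\subset N$. For $h\in L^p(R)$, the maps $a\mapsto a$ and $x\mapsto x\otimes h$ send our class to an element $\langle h\rangle\in HH_*(M,E)$. This element is linear in $h$ and invariant under conjugation of $h$. The original class is $\langle1\rangle$.

Choose orthogonal projections $f_k\in R$ of trace $2^{-k-1}$. Take $h=\sum_k2^kf_k$, which lies in $L^p(R)$ because $p<1$. Halving each $f_k$ writes $2h$ as a sum of two conjugates of $h-f_0$. So $\langle f_0\rangle=0$, and $\langle1\rangle=2\langle f_0\rangle=0$.
\end{proof}

With \eqref{MV} and \eqref{Morita}, the lemma gives isomorphisms
\begin{equation}\label{isos}
HH_*(N)\cong HH_*(M,L_0^p)\ \ (p>1),\qquad HH_*(M,\cF)\cong HH_*(M,\cL^p)\ \ (p<1).
\end{equation}

\begin{theorem}\label{HH}
One has $HH_q(N)=0$ for $q>0$, and $\tau:HH_0(N)\to\C$ is bijective. Consequently $HC_{2k+1}(N)=0$, and $\tau\circ S^k:HC_{2k}(N)\to\C$ is bijective, where $S$ is Connes' periodicity operator.
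\end{theorem}
\begin{proof}
The first map in \eqref{isos} factors through $HH_*(N,L^p(N))$. So $HH_*(N)$ injects into $HH_*(N,L^{3/2}(N))$. As a $U(N)$-module, $N=\C\oplus N_0$ with $N_0=\ker\tau$. Moreover $H_q(U(N);\C)=0$ for $q>0$. By Proposition \ref{stable} and the isomorphisms $M_d(N)\cong N$, it is enough to prove that
\[H_q(U(N);N_0)\to H_q(U(N);L^{3/2}(N))\]
is zero for all $q\geq0$.

A class on the left comes from some $z\in H_q(\Gamma;Q_0)$. Here $Q\subset N$ is separable, $Q_0=Q\cap N_0$, and $\Gamma\subset U(Q)$ is countable. By Lemma \ref{acyc} we can take $\Gamma$ acyclic.

Let $\pi$ be a morphism from $\Gamma$ to the unitary group of some $Q^{\bar\otimes\Sigma}\vt D$. Let $\xi$ be an equivariant linear map from $Q_0$ to the $L^{3/2}$ space of this algebra. Composing with a standard embedding, they send $z$ to a class $[\pi,\xi]\in H_q(U(N);L^{3/2}(N))$. It is linear in $\xi$ and independent of the embedding. We claim that
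\begin{equation}\label{drop}
[\pi\pi',\xi]=[\pi,\xi]\quad\text{if $\pi'(\Gamma)$ commutes with $\pi(\Gamma)$ and with $\xi(Q_0)$.}
\end{equation}
Indeed, the first projection $\Gamma\times\Gamma\to\Gamma$ is an isomorphism on homology with coefficients in $Q_0$, since $\Gamma$ is acyclic. So its sections $g\mapsto(g,g)$ and $g\mapsto(g,1)$ agree on $z$, which proves \eqref{drop}. In particular
\[[\pi,\xi]=2[\pi_{1/2},\xi\otimes e_{11}].\]

Let now $\pi$ and $\xi$ be the inclusions, and let $\Phi,\Phi'$ be as in \eqref{Phi}. For $v\in Q_0$, let $v_i$ be its copy in the $i$-th tensor factor, and put
\[\Xi(v)=\sum_k\Big(\sum_{i\in\Sigma_k}v_i\Big)f_k .\]
The $v_i$ are orthogonal in $L^2$. So the $k$-th term has $L^{3/2}$ norm at most $2^{k/2}2^{-2k/3}\|v\|_2$, and the series converges. The map $\Xi$ is equivariant for $\Phi$. Define $\Xi'$ in the same way with $\Sigma_k\sqcup\Sigma_k$.

The map $\Xi'$ is a sum of two copies of $\Xi$, so \eqref{drop} gives $[\Phi',\Xi']=2[\Phi,\Xi]$. Cutting by $f_0$ and $1-f_0$ and using \eqref{drop} again, we get
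\[[\Phi,\Xi]=\tfrac12[\pi,\xi]+\tfrac12[\Phi',\Xi'] .\]
Hence $[\pi,\xi]=0$. The statement on cyclic homology follows from Connes' exact sequence.
\end{proof}

\section{$K$-theory of Schatten ideals}\label{s4}
In this section we compute $K_n(M:\cL^p)$ for small $p$. The plan is that of Wodzicki \cite{Wo2} and of Corti\~nas and Thom \cite{CT} in type I.

Put $\cL=\bigcup_p\cL^p$, and let $\cK$ be the norm closure of $\cF$. Then $K_*^\tp(\cK)=K_*^\tp(N)$ is $\R$ in even degrees and $0$ in odd degrees. The infinite repetition argument gives $K_*(M)=K_*^\tp(M)=0$.

The algebra $M$ is the directed union of the algebras $Q\vt\B$, and the morphisms $x\mapsto xf$ of Section \ref{s2} respect all our ideals. So $\theta_t$ is defined on the $K$-theory and cyclic homology of these ideals and of their quotients. It commutes with the natural maps between these groups. On $HC_{2k}(N)=\C$ it is multiplication by $t$.

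\begin{prop}\label{HC}
One has $HC_*(M/\cL)=0$, and $HC_n(M/\cL^p)\cong HC_{n-1}(N)$ for $p<1$.
\end{prop}
\begin{proof}
By polar decomposition, every finitely generated one-sided ideal of $M$ is principal and projective. So every ideal $J$ is flat, and its $k$-th derived tensor power over $M$ is $J^k$.

Following Quillen \cite{Qu}, replace $M/J$ by the quasi-isomorphic differential graded algebra $J\to M$. Filter its Hochschild complex by the number $k$ of tensor factors in $J$. For $k=0$ the graded piece computes $HH_*(M)$. For $k\geq1$ it has a subcomplex formed by the chains whose first factor lies in $J$. Up to shifts, this subcomplex and the quotient by it are bar constructions computing $HH_*(M,J^k)$.

Hence an inclusion $J\subset J'$ induces an isomorphism $HH_*(M/J)\cong HH_*(M/J')$ provided that $HH_*(M,J^k)\cong HH_*(M,J'^k)$ for all $k\geq1$. The same then holds for cyclic homology.

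We have $\cF^k=\cF$, $\cL^k=\cL$ and $(\cL^p)^k=\cL^{p/k}$. By Lemma \ref{swindle} the criterion applies to $0\subset\cL$, and $HC_*(M)=0$. By \eqref{isos} it applies to $\cF\subset\cL^p$. Finally, excision \cite{Wo} gives $HC_n(M/\cF)=HC_{n-1}(\cF)=HC_{n-1}(N)$.
\end{proof}

We shall use the following factorisation. Let $S\subset\cL^p$ be finite. Choose a positive injective operator $h_0\in\bigcap_q\cL^q$, and put
\begin{equation}\label{fact}
h=\Big(h_0^2+\sum_{x\in S}(x^*x+xx^*)\Big)^{1/2}.
\end{equation}
Then $h\in\cL^p$ is not a zero divisor, and $S\subset Mh\cap hM$.

\begin{prop}\label{Bott}
The comparison map $K_n(M:\cL)\to K_n^\tp(\cK)$ is bijective for all $n$.
\end{prop}
\begin{proof}
Let $\cL_\B\subset\B$ be the union of the usual Schatten ideals. By \cite[Sections 6 and 8]{CT}, the obstruction to bijectivity of the comparison map for a Schatten ideal of exponent at least $1$ is its cyclic homology, and $HC_*(\cL_\B)=0$. So the comparison map identifies $K_*(\cL_\B)$ with $K_*^\tp(\C)=\Z[\beta^{\pm1}]$, where $\beta$ has degree $2$.

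Taking cube roots in \eqref{fact} shows that $\cL$ and $\cL_\B$ have the triple factorisation property. So they satisfy excision in $K$-theory \cite[Theorem C]{SW}. We can therefore use Karoubi's periodicity argument (see \cite{Ro}). The tensor product of operators and the identification $\B\vt M\cong M$ make $K_*(M:\cL)=K_*(\cL)$ a module over $K_*(\cL_\B)$. The class of a rank one projection acts as the identity, and the comparison map is linear over $\Z[\beta^{\pm1}]$. It is thus enough to treat $n=0$ and $n=-1$.

The case $n=0$ holds because $\cL$ is dense in $\cK$ and stable under holomorphic functional calculus. Next, $K_{-1}(M:\cL)=K_0(M/\cL)$. Elements of $1+\cK$ are invertible modulo $\cF$, so $\cK/\cL$ lies in the Jacobson radical of $M/\cL$. Hence $K_0(M/\cL)$ injects into $K_0(M/\cK)=K_1^\tp(\cK)=0$.
\end{proof}

The ideals $\cL^p$ are not idempotent, so excision is not available for them. We use a substitute with uniform bounds. Its proof adapts arguments of Suslin \cite{Su} and of Suslin and Wodzicki \cite{SW}; see also \cite{GH}.

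\begin{dfn}
Let $I$ be an ideal, not necessarily closed, of a unital $C^*$-algebra $A$. The pair $(A,I)$ is \emph{admissible} if for every $s\geq1$ and every finite $S\subset I^{s+1}$ there is a positive $\varepsilon\in I$, not a zero divisor in $A$, with $S\subset I\varepsilon^s\cap\varepsilon^sI$.
\end{dfn}
If $(A,I)$ is admissible, then so is $(A,I^a)$, as one sees by using $\varepsilon^a$. The pair $(M,\cL^p)$ is admissible: take $\varepsilon=h^{1/(s+1)}$ in \eqref{fact}.

Let $GL(I)$ and $G_I$ be the kernel and the image of $GL(A)\to GL(A/I)$. Let $F(I)$ be the homotopy fibre of $BGL(A)^+\to BG_I^+$. It is connected, and $\pi_nF(I)=K_n(A:I)$ for $n\geq1$. There is a natural map $BGL(I)\to F(I)$.

\begin{lem}\label{triv}
If $(A,I)$ is admissible, conjugation by $GL(A)$ fixes every element in the image of $H_n(GL(I^{n+1}))\to H_n(GL(I))$.
\end{lem}
\begin{proof}
Assume $n\geq1$. Let $z$ come from a finitely generated group $\Gamma\subset GL_d(I^{n+1})$. Let $a\in A^d$ and $u=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. For $g\in\Gamma$,
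\[u^{-1}\begin{pmatrix}g&0\\0&1\end{pmatrix}u=\begin{pmatrix}g&(g-1)a\\0&1\end{pmatrix}.\]
Choose $\varepsilon$ so that $(g-1)a$ has entries in $I\varepsilon^n$ for the generators $g$ of $\Gamma$. This then holds for all $g\in\Gamma$.

Let $V_s$ be the space of columns of length $d$ over $I\varepsilon^s$. Let $\Lambda$ be the abelian group generated by the elements $1+t\varepsilon$, $t\in\N$, and put $L=\Gamma\times\Lambda$. Then $V_s\rtimes L$ is a group of triangular matrices in $GL_{d+1}(I)$. Its homology is computed by a spectral sequence with $E^2_{i,b}=H_i(L;\bigwedge^bV_s)$.

The subgroup $\Lambda$ is central in $L$. So right multiplication by $1+t\varepsilon$ on $V_s$ induces the identity on $E^2$. The endomorphism $\bigwedge^b(1+t\varepsilon)$ is a polynomial in $t$ with leading coefficient $\bigwedge^b\varepsilon$. Hence $\bigwedge^b\varepsilon$ induces zero on $E^2_{i,b}$ for $b>0$.

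Right multiplication by $\varepsilon$ is an isomorphism $V_s\to V_{s+1}$ of $L$-modules. It follows that the inclusion $V_{s+1}\subset V_s$ induces zero on $E^2_{i,b}$ for $b>0$. The kernel of $H_n(V_n\rtimes L)\to H_n(L)$ has a filtration with $n$ steps, indexed by $b=1,\dots,n$. So this kernel maps to zero in $H_n(V_0\rtimes L)$.

The inclusion of $\Gamma$ and its conjugate by $u$ are morphisms to $V_n\rtimes L$ with the same projection to $L$. Thus $u$ fixes $z$. The same argument applies to any column of index greater than $d$, and symmetrically to rows. So $z$ is fixed by the elementary matrices $e_{ik}(x)$ and $e_{ki}(x)$ with $i\leq d<k$. These generate the elementary group $E(A)$. Finally, if $\gamma\in GL_{d'}(A)$ and $d'\geq d$, then $\gamma$ acts on $z$ as $\gamma\oplus\gamma^{-1}\in E(A)$ does.
\end{proof}

\begin{prop}\label{pro}
For every $n$ there is an integer $r$ such that, for every admissible pair $(A,I)$ and every $m\leq n$:
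\begin{enumerate}
\item the image of $H_m(F(I^r))$ in $H_m(F(I))$ is contained in that of $H_m(GL(I))$;
\item the kernel of $H_m(GL(I^r))\to H_m(F(I^r))$ maps to zero in $H_m(GL(I))$.
\end{enumerate}
\end{prop}
\begin{proof}
Call a functor $Y(I)$ negligible if there is an $r$ such that $Y(I^r)\to Y(I)$ is zero for all admissible pairs. This property passes to subquotients and extensions. It is enough to show that the relative groups $Z_m(I)=H_m(F(I),BGL(I))$ are negligible. We use induction on $m$, starting from $Z_0=0$.

Pull back $BGL(A)^+\to BG_I^+$ along the acyclic map $BG_I\to BG_I^+$. This gives a fibration over $BG_I$ with fibre $F(I)$. It receives a map from the fibration $BGL(A)\to BG_I$, and this map is a homology isomorphism on total spaces. So there is a spectral sequence
\[H_a(G_I;Z_b(I))\Rightarrow0 .\]
By induction the terms with $b<m$ are negligible. Hence so is $H_0(G_I;Z_m)=Z_m/\mathfrak aZ_m$, where $\mathfrak a$ is the augmentation ideal of $\Q[GL(A)]$. The functor $\mathfrak aZ_m/\mathfrak a^2Z_m$ is a quotient of $\mathfrak a\otimes Z_m/\mathfrak aZ_m$, so it is negligible too.

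Consider the exact sequence
\[H_m(F(I))\to Z_m(I)\to H_{m-1}(GL(I)).\]
The group $GL(A)$ acts trivially on $H_m(F(I))$, since $F(I)$ is the connected fibre of a map of infinite loop spaces. By Lemma \ref{triv}, it fixes the image of $Z_m(I^m)$ in $H_{m-1}(GL(I))$. So $\mathfrak a^2$ annihilates the image of $Z_m(I^m)$ in $Z_m(I)$. Thus $\mathfrak a^2Z_m$ is negligible, and therefore so is $Z_m$.
\end{proof}

\begin{theorem}\label{Lp}
Let $n\geq1$. For $p$ small enough there is an exact sequence
\[0\to K_{n+1}^\tp(N)\to HC_{n-1}(N)\to K_n(M:\cL^p)\to0,\]
and the surjection commutes with the operators $\theta_t$.
\end{theorem}
\begin{proof}
Goodwillie's theorem \cite{Go} gives a natural isomorphism $K_{n+1}(A:I)\cong HC_n(A:I)$ for a nilpotent ideal $I$ of a $\Q$-algebra $A$. The ideal $\cL/\cL^p$ is a directed union of nilpotent ideals. With Proposition \ref{HC}, we obtain for $p<1$
\[K_{n+1}(M/\cL^p:\cL/\cL^p)\cong HC_n(M/\cL^p)\cong HC_{n-1}(N).\]
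By Proposition \ref{Bott}, the exact sequence of the ideals $\cL^p\subset\cL$ becomes
\[K_{n+1}(M:\cL^p)\to K_{n+1}^\tp(\cK)\to HC_{n-1}(N)\to K_n(M:\cL^p)\to K_n^\tp(\cK).\]
It remains to see that, for fixed $j\geq1$, the map $K_{2j}(M:\cL^p)\to K_{2j}^\tp(\cK)$ is zero when $p$ is small.

Let $r$ be given by Proposition \ref{pro} in degree $2j$, and let $p\leq1/r$. The comparison map factors through the natural map $F(\cL^1)\to BGL^\tp(\cK)$. The ideal $\cL^1$ is a Banach algebra with the continuous trace $\Tr$. It is dense in $\cK$ and stable under holomorphic functional calculus, so $BGL^\tp(\cL^1)\simeq BGL^\tp(\cK)$.

Let $y\in K_{2j}(M:\cL^p)$. By Proposition \ref{pro}, its Hurewicz image in $H_{2j}(F(\cL^1))$ comes from $H_{2j}(GL(\cL^1))$. So $\ch_j(y)=0$ by Proposition \ref{CW}(1). As $\ch_j$ is injective on $K_{2j}^\tp(\cK)=\R$, the image of $y$ is zero.
\end{proof}

\section{Infinite tensor products}\label{s5}
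In this section we return from the ideals $\cL^p$ to $N$. We show that a class which dies in $\cL^p$ is a telescoping sum of classes close to the identity. An infinite tensor product then gives a meaning to this sum. The passage to band operators is borrowed from controlled $K$-theory \cite{PW}.

\begin{theorem}\label{inj}
Let $n\geq1$. For $p$ small enough, the map $K_n(N)\to K_n(M:\cL^p)$ is injective.
\end{theorem}
\begin{proof}
Let $r$ be given by Proposition \ref{pro} in degree $n$. It is enough to treat $p=1/(2r^2)$. Let $x$ be in the kernel.

\medskip\noindent\emph{Step 1: band operators.}
Relative $K$-theory commutes with directed unions. So there are finite self-adjoint sets $S\subset M$ and $S_0\subset S\cap\cL^p$ with the following property. If $\mathcal C\subset M$ is a unital subring containing $N$ and $S$, and $\mathcal J$ is an ideal of $\mathcal C$ containing $N$ and $S_0$, then $x$ maps to zero in $K_n(\mathcal C:\mathcal J)$.

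Put $c=|S|+2$ and $\lambda=c^{-1/p}$. Denote the left support by $\ell$. Define projections by $f_0=e$ and
\[f_k=f_{k-1}\vee e_k\vee\bigvee_{a\in S}\ell(af_{k-1})\vee\bigvee_{a\in S_0}1_{(\lambda^k,\infty)}(|a|).\]
They increase to $1$. By Chebyshev's inequality,
\[\Tr f_k\leq(c-1)\Tr f_{k-1}+O(c^k),\]
so $\Tr f_k=O(c^k)$. Put $q_0=e$ and $q_k=f_k-f_{k-1}$. For $a\in S$ we have $q_laq_k=0$ if $|l-k|>1$. For $a\in S_0$ we have $\|aq_k\|\leq\lambda^{k-1}$ if $k\geq2$.

We may therefore take for $\mathcal C$ the ring of all $a\in M$ such that $q_laq_k=0$ for $|l-k|$ large. For $\mathcal J$ we take the ideal of those $a\in\mathcal C$ with $\|aq_k\|=O(\lambda^k)$.

\medskip\noindent\emph{Step 2: a telescoping equation.}
Let $\cA$ be the following additive category. An object is a sequence $(g_k)_{k\in\Z}$ of finite projections of $M$, with $g_k=0$ for $k\ll0$ and $\Tr g_k=O(c^k)$ as $k\to\infty$. A morphism from $(g_k)$ to $(g'_k)$ is a bounded sequence $a_k\in g'_kMg_k$. Let $\cI$ be the ideal of morphisms with $\|a_k\|=O(\lambda^k)$. The shift $(\sigma g)_k=g_{k-1}$ is an automorphism of $\cA$ which preserves $\cI$. Placing $N$-modules in degree $m$ gives maps $\delta_m:K_n(N)\to K_n(\cA:\cI)$.

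Consider the twisted Laurent category $\cA_\sigma[t^{\pm1}]$. In it, the endomorphism ring of the object $(q_k)$ is $\mathcal C$, and the ideal generated by $\cI$ meets $\mathcal C$ in $\mathcal J$. So $\delta_0x$ maps to zero in the relative $K$-theory of this category.

By L\"uck and Steimle \cite[Theorem 0.1]{LS}, the nonconnective $K$-theory spectrum of a twisted Laurent category splits naturally into the mapping torus of the automorphism and two Nil terms. We apply this to $\cA$ and to $\cA/\cI$, and take homotopy fibres. It follows that $\delta_0x=y-\sigma y$ for some $y\in K_n(\cA:\cI)$.

Let $\cA_+$ be the full subcategory of sequences vanishing for $k<0$. Then $\cA$ is the increasing union of the $\sigma^{-m}\cA_+$. After applying some power $\sigma^m$, our equation holds in $\cA_+$. Every object of $\cA_+$ is a retract of a finite sum of copies of $(e_{c^k})_{k\geq0}$. The endomorphism ring of this object is the $C^*$-algebra of bounded sequences
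\[A=\prod_{k\geq0}M_{c^k}(N).\]
Let $I=\varepsilon A$, where $\varepsilon=(c^{-2k})_k$ is central. The pair $(A,I)$ is admissible. As $\lambda=c^{-2r^2}$, the ideal $\cI$ corresponds to $I^{r^2}$. We have obtained an element $y$ with
\begin{equation}\label{tele}
\delta_mx=y-\sigma y\quad\text{in }K_n(A:I^{r^2}).
\end{equation}
Here $\delta_m$ is induced by the corner embedding of $N$ in the $m$-th factor. The map $\sigma$ is induced by the endomorphism of $A$ given by
\[(\sigma a)_0=0,\qquad(\sigma a)_{k+1}=a_k\otimes e_{11}\in M_{c^k}(N)\otimes M_c(\C).\]
As usual, a non-unital morphism $\phi$ acts on invertible matrices by $g\mapsto\phi(g)+1-\phi(1)$.

\medskip\noindent\emph{Step 3: passage to group homology.}
Let $\bar x\in H_n(GL(N))$ be the Hurewicz image of $x$. It is primitive. Apply Proposition \ref{pro}(1) to the pair $(A,I^r)$. It shows that the Hurewicz image of $y$ in $H_n(F(I^r))$ comes from some $z\in H_n(GL(I^r))$.

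By \eqref{tele}, the class $z-\sigma z-\delta_m\bar x$ maps to zero in $H_n(F(I^r))$. The reduced coproduct of $z$ also maps to zero in $H_*(F(I^r))^{\otimes2}$, since spherical classes are primitive. So it is a sum of tensors with one factor in the kernel of $H_*(GL(I^r))\to H_*(F(I^r))$. By Proposition \ref{pro}(2), the image of $z$ in $H_n(GL(I))$ is therefore primitive and satisfies
\begin{equation}\label{tele2}
\delta_m\bar x=z-\sigma z .
\end{equation}

For $d\geq1$ and separable $Q\subset N$, let $G_d(Q)$ be the group of sequences $g_k\in GL_{dc^k}(Q)$ with $\|g_k-1\|=O(c^{-2k})$. The group $GL(I)$ is the directed union of these groups. So we may assume that $z\in H_n(G_d(Q))$ and $\bar x\in H_n(GL_d(Q))$ are primitive, and that \eqref{tele2} holds in $H_n(G_d(Q))$.

\medskip\noindent\emph{Step 4: summation.}
For $g\in G_d(Q)$ put
\[T(g)=\bigotimes_{k\geq0}g_k^{\otimes dc^k}.\]
The product converges in norm, because $\sum_kdc^k\|g_k-1\|<\infty$. So $T$ is a morphism from $G_d(Q)$ to the invertible group of the tracial tensor product of the algebras $M_{dc^k}(Q)^{\bar\otimes dc^k}$. This algebra has the form $Q^{\bar\otimes\Sigma}\vt R$. We use the brackets of Section \ref{s2}, first for the class $z$.

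For $1\leq i\leq c$, let $e_{ii}\in M_c(\C)$ be the diagonal matrix units, and put
\[T_i(g)=\bigotimes_{k\geq0}\big(g_k\otimes e_{ii}+1\otimes(1-e_{ii})\big)^{\otimes dc^k}\in Q^{\bar\otimes\Sigma}\vt R\vt M_c(\C)^{\bar\otimes\Sigma}.\]
These morphisms commute with each other, and their product is $T\otimes1$. They differ by automorphisms of the hyperfinite factor $M_c(\C)^{\bar\otimes\Sigma}$. So Lemma \ref{std} and \eqref{add} give $[T]=c[T_1]$.

On the other hand, $T\circ\sigma$ is $T_1^{\otimes c}$ up to a relabelling of tensor factors. So $[T\circ\sigma]=c[T_1]$ by \eqref{mult}. Hence $T$ sends $z-\sigma z$ to zero in $H_n(GL(N))$.

We now take brackets for the class $\bar x$. Put $a=dc^m$, and let $\pi$ be the corner inclusion of $GL_d(Q)$ in the invertible group of $Q\otimes M_a(\C)$. Then $T\circ\delta_m$ is a copy of $\pi^{\otimes a}$, so $[T\circ\delta_m]=a[\pi]$. This is the image of $\bar x$ under the block sum of $a$ copies of $\pi$. That block sum takes values in
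\[Q\otimes M_a(\C)\otimes M_a(\C)\subset N\otimes M_a(\C).\]
The unitary exchanging the two matrix factors conjugates it to the usual inclusion $GL_d(Q)\subset GL_a(N)$. So $T$ sends $\delta_m\bar x$ to $\bar x\in H_n(GL(N))$.

By \eqref{tele2} we conclude that $\bar x=0$. The rational Hurewicz map of the $H$-space $BGL(N)^+$ is injective, so $x$ is torsion. Since $K_n(N)$ is torsion free, $x=0$.
\end{proof}

\section{Algebraic $K$-theoretic definition of $\alpha$-invariants}\label{s6}
In this section we prove the main theorem and apply it to flat bundles.

\begin{theorem}\label{main}
Let $P$ be a separable tracial von Neumann algebra and let $N=W(P)^\omega$, for instance $N=R^\omega$. For all $j\geq1$ one has $K_{2j}(N)=K^\rel_{2j}(N)=0$, and the maps
\[b_j:K_{2j-1}(N)\to\R,\qquad\cs_j:K^\rel_{2j-1}(N)\to\C\]
are isomorphisms.
\end{theorem}
\begin{proof}
Take $p$ small. By Theorems \ref{HH} and \ref{Lp}, $K_{2j}(M:\cL^p)=0$. So $K_{2j}(N)=0$ by Theorem \ref{inj}.

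By Theorems \ref{HH} and \ref{Lp} again, $K_{2j-1}(M:\cL^p)$ is the quotient of $\C$ by a nonzero subgroup. This subgroup is stable under the $\theta_t$, that is, under multiplication by all $t\in(0,1]$. Hence it is a real subspace. So $K_{2j-1}(M:\cL^p)$ is a real vector space of dimension at most $1$, on which $\theta_t$ is multiplication by $t$.

By Theorem \ref{inj}, $K_{2j-1}(N)$ is a subgroup of this space stable under the $\theta_t$, hence a subspace. The map $b_j$ is linear on it, since $b_j\theta_t=tb_j$. It is not zero, since it is not zero on the image of $K_{2j-1}(\C)$. So it is bijective.

As $K^\tp_{2j+1}(N)=0$, the sequence \eqref{les} gives $K^\rel_{2j}(N)=0$ and an exact sequence
\[0\to K^\tp_{2j}(N)\to K^\rel_{2j-1}(N)\to K_{2j-1}(N)\to0 .\]
By Proposition \ref{CW}, $\cs_j$ maps the subgroup isomorphically onto $\R$, and induces $b_j$ from the quotient to $\C/\R$. So $\cs_j$ is bijective.
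\end{proof}

Thus the classes $\cs_j$ and $b_j$ define weak equivalences
\[\Krel(N)\simeq\prod_{j\geq1}K(\C,2j-1),\qquad BGL(N)^+\simeq\prod_{j\geq1}K(\R,2j-1).\]
This gives the intrinsic definition of the $\alpha$-invariant for arbitrary holonomy.

\begin{cor}\label{alpha}
For a compact manifold $X$ there is a natural bijection
\[[X,\Krel(R^\omega)]\cong K^1(X;\C).\]
If $V$ is a trivialised flat complex vector bundle over $X$, the class of $V\otimes R^\omega$ corresponds to the $\alpha$-invariant of $V$.
\end{cor}
\begin{proof}
The classes $\cs_j$ identify the left side with $H^{\mathrm{odd}}(X;\C)$, and the Chern character does the same for the right side. The unit $\C\to R^\omega$ preserves the trace, hence the classes $\cs_j$.
\end{proof}

The next corollary says that there are no further invariants. Its second part computes the algebraic analogue of the $K$-theory with real coefficients of \cite{AAS2}.

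\begin{cor}
Consider the category of separable unital $C^*$-algebras with a tracial state, and unital trace-preserving morphisms.
\begin{enumerate}
\item Two trivialised flat $A$-bundles over a compact manifold $X$ have the same Chern--Simons classes if and only if, for some morphism $A\to A'$, they have the same class in $[X,\Krel(A')]$.
\item The limit $\varinjlim_AK_n(A)$ over this category is $\R$ for odd $n\geq1$, and $0$ for even $n\geq2$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $P$ be the von Neumann algebra generated by $A$ in the representation defined by its trace. This gives a trace-preserving morphism $A\to N=W(P)^\omega$. Any class or homotopy over $N$ parametrised by a finite complex is already defined over a separable $C^*$-subalgebra of $N$. Part 1 now follows from the description of $\Krel(N)$.

Using tensor products, every element of the limit in part 2 is represented in a single $K_n(A)$. By Theorem \ref{main}, it vanishes in the limit if $n$ is even, or if $n=2j-1$ and $b_j$ vanishes on it. The same theorem shows that $b_j$ maps the limit onto $\R$.
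\end{proof}

Trivialisations can also be dispensed with.

\begin{cor}
Let $\mathbf Y$ be the homotopy pullback of
\[BGL^\tp(\C)\longrightarrow BGL^\tp(R^\omega)\longleftarrow BGL(R^\omega)^+ .\]
Then $\pi_{2j}\mathbf Y=0$ and $\pi_{2j-1}\mathbf Y\cong\C/\Z$ for $j\geq1$. The natural map $BGL(\C)^+\to\mathbf Y$ induces on $K_{2j-1}(\C)$ the Chern--Simons invariant $\cs_j$ modulo $\Z$.
\end{cor}
\begin{proof}
The fibre of $\mathbf Y\to BGL^\tp(\C)$ is $\Krel(R^\omega)$. By Proposition \ref{CW}(2), the connecting map in degree $2j$ is, up to sign, the inclusion $\Z\to\C$. This gives the homotopy groups. Every class in $K_{2j-1}(\C)$ lifts to $K^\rel_{2j-1}(\C)$, and the map to $K^\rel_{2j-1}(R^\omega)=\C$ is $\cs_j$.
\end{proof}

\begin{rems}\
\begin{enumerate}
\item Up to normalisation, the map $K_{2j-1}(\C)\to K_{2j-1}(R^\omega)=\R$ is the Borel regulator. The maps $b_j$ play in all odd degrees the role that the Fuglede--Kadison determinant plays in degree one.
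\item If $P$ is any separable $\II_1$ factor, Theorem \ref{main} shows that the kernel of $b_j$ on $K_{2j-1}(P)$, and the whole of $K_{2j}(P)$, vanish in a larger factor. It does not compute $K_*(P)$. In particular we do not know whether the theorem holds for $R$. The proof needs commuting conjugates of every separable subalgebra, and a separable factor does not have them.
\end{enumerate}
\end{rems}

\end{document}
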